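\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
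\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Phase Transitions without the Calabi--Yau Condition]{Phase Transitions in All Genera without the Calabi--Yau Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the phases of a gauged linear sigma model with arbitrary reductive gauge group, without assuming the Calabi--Yau condition. When the critical locus has finite affine quotient, we construct one cohomological field theory whose coefficients are rational functions of the K\"ahler parameters, and we prove that it contains the theory of every phase as a direct summand, in all genera and all sectors. The summand is cut out by the vacua that tend to zero at the large radius limit of the phase. It follows that the theory can only grow as the stability parameter moves in the anticanonical direction. For Calabi--Yau complete intersections, this extends the correspondence of Clader and Ross to all genera, sectors, and weights.
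\end{abstract}

\maketitle

\section{Introduction}

The gauged linear sigma model (GLSM) of Witten \cite{Wi} is built from a representation $V$ of a reductive group $G$ and a $G$-invariant polynomial $W$. Its mathematical version, due to Fan--Jarvis--Ruan \cite{FJR}, also depends on a character $\theta$ of $G$, and it counts curves in the critical locus of $W$ on the GIT quotient
\[X_\theta=[V^{ss}(\theta)/G].\]
In physics the various $X_\theta$ are limits, or \emph{phases}, of a single theory, so their invariants ought to be related.

Clader and Ross \cite{CR} proved such a relation for a complete intersection $Z$ of degrees $d_1,d_2,\dots$ in a weighted projective space with weights $w_1,w_2,\dots$. Here $G=\C^*$, one phase gives the Gromov--Witten theory of $Z$, and the other is of Landau--Ginzburg type. They assume the Calabi--Yau condition $\sum w_i=\sum d_j$ and two arithmetic conditions (A1) and (A2), the first being that every $w_i$ divides every $d_j$. Their theorem identifies the ambient and narrow parts of the two genus-zero theories after analytic continuation.

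We remove all three assumptions, together with the restrictions on the genus, the sectors, and the gauge group. Without the Calabi--Yau condition the state spaces of two phases can have different dimensions, so the statement has to change. The physical explanation \cite{Wi,MP} is that in each limit some vacua escape to infinity, and the phase sees only those that remain. Our main result makes this precise. We call a model \emph{compact} if the affine quotient of $\Crit(W)$ is finite; the models of \cite{CR} are compact.

\begin{result}[see Theorem \ref{main} for a precise statement]
A compact GLSM has a single cohomological field theory, rational in the K\"ahler parameters, of which every phase is a direct summand up to the action of Givental's group. The summand belonging to a phase is given by the vacua that tend to zero in its large radius limit.
\end{result}

\begin{result}[see Theorem \ref{main2} for a precise statement]
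For $t>0$, the theory of a phase $\theta$ is a summand of the theory of a phase $\theta+t\det V$. A phase whose chamber has $\det V$ in its closure contains every other phase, and a phase whose chamber has $-\det V$ in its closure is contained in every other phase.
\end{result}

In the Calabi--Yau case, the genus-zero correspondence for hypersurfaces is due to Chiodo--Ruan \cite{ChR} and Chiodo--Iritani--Ruan \cite{CIR}. In higher genus it was proved for maximal Fermat quotients by Iritani--Milanov--Ruan--Shen \cite{IMRS} and for the quintic in genus one by Guo--Ross \cite{GR}. Very recently Chang--Chao--Fan \cite{CCF} and Guo--Janda--Ruan \cite{GJR} treated the quintic in all genera, and \cite{CCF} also states an extension to Fermat hypersurfaces. Beyond the Calabi--Yau case, Acosta \cite{Ac} and Acosta--Shoemaker \cite{AS} obtained genus-zero correspondences by asymptotic expansion. Without a superpotential, there are decomposition theorems of Iritani for toric stacks \cite{Ir1} and for the quantum cohomology of blowups \cite{Ir2}, and of Gu--Yu--Yu for the quantum cohomology of simple wall-crossings \cite{GYY}. Further results for larger gauge groups are in \cite{AL,GW,PSW,Sh}.

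The proof uses an auxiliary model, nearly Fano, whose target $M$ carries a torus action. Each chamber of the original model contributes a fixed component, which is a flag bundle over $X_\theta$. For two phases $\theta_a$ and $\theta_b$ we obtain
\begin{equation}\label{diagram}
\cT^{\theta_a}\;\xleftarrow{\text{ leading term }}\;\cT_a\;\subset\;\cT^M\;\supset\;\cT_b\;\xrightarrow{\text{ leading term }}\;\cT^{\theta_b}.
\end{equation}
The theory $\cT^M$ is rational for dimension reasons, and the inclusions are summands given by localization. A Galois automorphism in an auxiliary variable makes $\cT_a$ and $\cT_b$ overlap. To see that the overlap is as large as possible we count vacua, using relations that come from Hecke modifications.

Several ingredients have precedents. The model $M$ is a relative of mixed-spin-P theory \cite{CLLL,CGL}. The exchange of two fixed loci by monodromy, followed by passage to the pure degree, appears for the quintic in \cite{CCF}. The localization argument is Givental's \cite{Gi}, the caps are modeled on Okounkov's \cite{Ok}, and flags are used as in Mochizuki's master spaces \cite{Mo}. The Hecke relations are a form of the Coulomb branch relations of \cite{MP,BFN}.

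We work with $0^+$-stable quasimaps with at least one marking, and only in chambers without strictly semistable points. Broad insertions are defined by a topological form of cosection localization (Section \ref{vc}), which we do not compare with the construction of Favero--Kim \cite{FK}. Outside the Calabi--Yau case, our Givental transformations are formal series.

\subsection{Precise statements of results}

Let $\hG$ be the space of rational characters of $G$, written additively. A \emph{phase} is a character $\theta$ with $V^{ss}(\theta)=V^s(\theta)\neq\emptyset$. Its \emph{chamber} $C_\theta$ is the open cone of characters with the same semistable locus. There are finitely many chambers.

Degrees of curves lie in a lattice $\bL\subset\Hom(\hG,\Q)$, which we allow ourselves to refine. Let $\C(q)$ be the field generated by the monomials $q^\beta$ with $\beta\in\bL$, and give $q^\beta$ the degree $|\beta|:=\beta(\det V)$. Let $K_\theta\supset\C(q)$ be the fraction field of the ring of series supported in a translate of the cone dual to $C_\theta$. It has a valuation with $\nu_\theta(q^\beta)=\beta(\theta)$.

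In Section \ref{setup} we attach to each phase the following data over $K_\theta$:
\begin{enumerate}
\item the full state space $\cH^\theta$, with its pairing;
\item the classes $\Omega^\theta_{g,n}:(\cH^\theta)^{\otimes n}\to H^*(\Mbar_{g,n})$;
\item a map $\kappa^\theta:\bH\to\cH^\theta[[z]]$ that deforms the restriction from the state space $\bH$ of the Artin stack $[V/G]$.
\end{enumerate}
We call such a package $\cT^\theta$ a \emph{framed theory}. Two framed theories are \emph{equivalent}, written $\simeq$, if a Givental transformation $R(z)$ carries one to the other. The map $\kappa$ makes the state space a module over $\sA:=H^*(BG)$, and the \emph{vacua} of a framed theory are the joint eigenvalues of $\sA$. A vacuum $v$ is \emph{$\theta$-small} if $\nu_\theta(v(a))>0$ for all $a\in\sA$ of positive degree, where $\nu_\theta$ is extended to $\overline{K}_\theta$. Section \ref{framed} has the full definitions.

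\begin{theorem}\label{main}
For every compact model there is a framed theory $\cT$ over $\C(q)$ with the following property. For every phase $\theta$,
\[\cT\otimes K_\theta\;\simeq\;\cT^\theta\oplus\cT',\]
where the vacua of $\cT^\theta$ are the $\theta$-small vacua of $\cT$, and those of $\cT'$ are the others.
\end{theorem}

\begin{theorem}\label{main2}
Let $\theta$ be a phase of a compact model, and let $\cT$ be the theory constructed in the proof of Theorem \ref{main}.
\begin{enumerate}[(i)]
\item If $t>0$ and $\theta'=\theta+t\det V$ is a phase, then $\cT^\theta$ is a direct summand of $\cT^{\theta'}$ over a common field of series.
\item If $\det V\in\overline{C}_\theta$, then $\cT^\theta\simeq\cT\otimes K_\theta$.
\item If $-\det V\in\overline{C}_\theta$, then $\cT^\theta$ is the summand of $\cT$ at the zero vacuum. This summand is defined over $\C(q)$ and occurs in every phase.
\end{enumerate}
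\end{theorem}

In the Calabi--Yau case $\det V=0$, the result takes the analytic form used in \cite{CR}. Let $S_\theta$ be the two-point operator of Section \ref{g0}. Put $L_\theta=\exp(\sum_i D_i\log q_i/z)\,S_\theta$, where the $D_i$ form a basis of $\hG$ and $q^\beta=\prod_i q_i^{\beta(D_i)}$. The series $L_\theta\kappa^\theta(\gamma)$ are the $I$-functions of the phase.

\begin{corollary}\label{cy}
Let $\theta_\pm$ be phases of a compact Calabi--Yau model. Their generating series converge near the respective large radius limits and continue meromorphically along a general path between them. There is a degree-preserving symplectomorphism $\bU:\cH^{+}[z^{\pm1}]\to\cH^{-}[z^{\pm1}]$, independent of $q$, such that after continuation
\[\bU L_+\kappa^+(\gamma)=L_-\kappa^-(\gamma)\quad\text{for all }\gamma\in\bH.\]
Moreover, $R=L_-^{-1}\bU L_+$ is polynomial in $z$, and $\Omega^+=R^*\Omega^-$ in all genera.
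\end{corollary}

\subsection{Plan of the paper}

Section \ref{setup} defines the theories, and Section \ref{framed} develops the algebra of their summands. The Hecke relations are proved in Section \ref{hecke}. Section \ref{loc} constructs $M$ and the inclusions in \eqref{diagram}, and Section \ref{vertex} computes the leading terms. The main results are proved in Section \ref{transitions}.

\section{Definitions and Setup}\label{setup}

Cohomology has complex coefficients, degrees are complex degrees, and Koszul signs are suppressed.

\subsection{Input data}

As in \cite{FJR}, a model consists of a reductive group $G\subset GL(V)$, possibly disconnected, a commuting subgroup $\C^*_R\subset GL(V)$ that meets $G$ in a finite group, and a polynomial $W$. With $\Gamma=G\cdot\C^*_R$ and $\zeta:\Gamma\to\Gamma/G\cong\C^*$, one requires $W(gv)=\zeta(g)W(v)$. We make the usual assumption that $\C^*_R$ has nonnegative weights, though we need it only on $\C[V]^G$. From now on all models are compact. We identify $\hG$ with the space of rational characters of $\Gamma$ that are trivial on $\C^*_R$.

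\subsection{State spaces}\label{ss}

For $h\in G$ of finite order, with centralizer $Z_h$, put
\[\bH_h:=H^*_{Z_h}\big(V^h,\{\re W>0\}\big),\]
and shift degrees up by $\age_h(V)-\age_h(\mathfrak g)$. This is a finitely generated $\sA$-module. Replacing $V^h$ by its semistable locus and summing over conjugacy classes gives the state space of $X=X_\theta$,
\[\cH^\theta=H^*\big(\bar IX,\{\re W>0\}\big),\]
where $\bar IX$ is the rigidified inertia stack. Contraction by $\C^*_R$ identifies it with the cohomology of the vanishing cycles of $W$, which have compact support.

Let $\iota$ be the involution of $\bar IX$ that inverts $h$ and acts by an element of $\zeta^{-1}(-1)$, and let $\mathbf r$ be the order of $h$. By duality for vanishing cycles, the pairing $\eta(\gamma,\gamma')=\int\mathbf r^{-1}\gamma\cup\iota^*\gamma'$ is perfect (cf.\ \cite[Section 4]{FJR}). Its inverse $\Delta=\sum\phi_\mu\otimes\phi^\mu$ is $\mathbf r$ times the class of the graph of $\iota$, under the Thom--Sebastiani isomorphism.

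Let $T_h$ be a maximal torus of $Z_h$. The hypersurfaces of the coset $hT_h$ on which a nonconstant eigenvalue on $V\oplus\mathrm{End}(V)$ equals $1$ form an arrangement. It divides the universal cover of the compact part of $hT_h$ into relatively open bounded polytopes, which we call \emph{cells}. We say that $h$ is \emph{special} if it is a zero-dimensional cell. There are finitely many cosets $hT_h$ up to conjugacy \cite[IV.4]{BtD}, so there are finitely many special conjugacy classes. If $h$ fixes a stable point, then $T_h$ acts on $V^h$ with finite kernel, so $h$ is special. We set
\[\bH:=\bigoplus_{(h)\text{ special}}\bH_h.\]

The next construction applies to any reductive group $Z$ acting linearly on a space $V$ and preserving $W$; we mostly use it for $Z_h$ and $V^h$. For a rational cocharacter $\xi$ of $Z$, let $V^{\le0}$ be the sum of its nonpositive weight spaces, and let $P_\xi$ be the corresponding parabolic subgroup, with Levi factor $Z^\xi$. On $V^{\le0}$, the function $W$ is pulled back from $V^\xi$. Pulling back and then pushing forward along the proper map $Z\times_{P_\xi}V^{\le0}\to V$ defines
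\[\Ind_\xi:H^*_{Z^\xi}\big(V^\xi,\{\re W>0\}\big)\to H^*_Z\big(V,\{\re W>0\}\big).\]

\begin{lemma}\label{kirwan}
For any character $\theta$ of $Z$, restriction from $H^*_Z(V,\{\re W>0\})$ to the $\theta$-semistable locus is surjective. Its kernel is spanned by the images of the maps $\Ind_\xi$ with $\theta(\xi)>0$.
\end{lemma}

\begin{proof}
We follow Kirwan \cite{Ki}. Each unstable stratum is the isomorphic image of an open subset of $Z\times_{P_\xi}V^{\le0}$, for some $\xi$ with $\theta(\xi)>0$, and it retracts, preserving $W$, onto a semistable locus of $V^\xi$ for $Z^\xi$. The cocharacter $\xi$ acts trivially on that locus and with nonzero weights on the normal bundle. The Euler class of the normal bundle therefore acts injectively on the relative cohomology of the stratum, and the Gysin sequences are short exact. This proves surjectivity. Applying surjectivity to $Z^\xi$, every class on the stratum extends to a class $\delta$ on $V^\xi$, and $\Ind_\xi\delta$ extends its Gysin image with support on the closure of the stratum. Induction over the strata gives the kernel.
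\end{proof}

\subsection{Moduli spaces}\label{ms}

A \emph{stable LG quasimap} to $X$ consists of a marked twisted curve, a representable $\Gamma$-bundle whose $\zeta$-line bundle is identified with $\omega_{\log}$, and a section $u$ of the associated bundle $\cV$ with fiber $V$. The section is semistable at the markings, nodes, and generic points. There are no rational tails, and $\theta$ has positive degree on each rational bridge. For fixed $(g,n,\beta)$, the quasimaps to $\Crit(W)$ form a proper Deligne--Mumford stack \cite[Theorem 1.1.1]{FJR}.

We also use curves with prescribed components, on which there may be \emph{open} markings. These are fixed, possibly orbifold, points at which $u$ need not be semistable. Chains of rational bridges may be inserted at nodes and ordinary markings, but not at open ones. The properness arguments of \cite[Section 4]{CKM} and \cite[Section 2]{CCK} apply to these spaces with one addition. Near an open marking, a one-parameter family of curves is the quotient of a smooth surface by a cyclic group, and a bundle with section extends uniquely, hence equivariantly, across a point of that surface.

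A \emph{cap} is a quasimap from a parametrized $\P^1$ with an open marking at $0$ and an ordinary marking at $\infty$. If the monodromy at $0$ is $h$, then classes in $\bH_h$ can be inserted there.

\begin{lemma}\label{bound}
If $V^{ss}(\theta)\subset V^{ss}(\theta')$, then $\beta(\theta')\ge-c(2g-2+n)$ for all quasimaps to $X_\theta$, where $c$ depends only on $\theta'$.
\end{lemma}

\begin{proof}
The locus $V^{ss}(\theta')$ is covered by the nonvanishing loci of finitely many $\C^*_R$-homogeneous semi-invariants. On each component of the curve, one of them gives a nonzero section of a positive power of the line bundle of $\theta'$, twisted by a power of $\omega_{\log}$. Now sum over the components, on each of which $\deg\omega_{\log}\geq0$.
\end{proof}

In particular, all generating series below have coefficients in $K_\theta$. For caps and two-pointed rational curves the bound is zero, and $\beta(\theta)=0$ only for constant maps.

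\subsection{Virtual cycle}\label{vc}

We use a topological form of the constructions in \cite{PV,CFGKS,KL}. Let $\cQ$ be one of the moduli spaces above. Let $\fB$ be the smooth stack of underlying curves with bundles, with universal curve $\pi$ and markings $\mathcal G$. Choose a complex of vector bundles $[A\to B]$ representing $R\pi_*\cV$, such that restriction to $\mathcal G$ is represented by a surjection from $A$ \cite[Section 3.4]{CFGKS}. Then $\cQ$ is the zero locus of the tautological section $\mathsf s$ of $B$ on a Deligne--Mumford open substack $U\subset\mathrm{Tot}(A)$. The evaluation maps extend to a smooth map on $U$. Put $f=\sum_i\ev_i^*W$.

The differential $dW(u)$ gives a cosection
\[\sigma:B|_\cQ\to R^1\pi_*\cV(-\mathcal G)\to R^1\pi_*\omega=\O.\]
By Serre duality its zero locus is the proper stack $\cQ^{c}$ of quasimaps to $\Crit(W)$. With a suitable sign, $f\equiv\sigma(\mathsf s)$ modulo the square of the ideal of $\cQ$. Indeed, over a square-zero extension, $\mathsf s$ is the obstruction to extending $u$ with prescribed values at the markings. Its image under $\sigma$ is the obstruction to extending the form $W(u)$ with prescribed residues, which is the sum of those residues.

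Thus $\sigma$ extends locally to a section $\alpha$ of $B^\vee$ with $\alpha(\mathsf s)=f$. Over $U^-=\{\re f\le0\}$, the pair $(\mathsf s,\alpha)$ takes values in the cone
\[\{(b,\alpha)\in B\oplus B^\vee\;|\;\re\alpha(b)\le0\},\]
and it vanishes exactly on $\cQ^c$. The inclusion of $B$ in this cone is a homotopy equivalence off the zero section, so the cone has a Thom class. Pulling it back gives
\[e(\mathsf s,\sigma)\in H^*_{\cQ^c}(U^-).\]
No global choice of $\alpha$ is needed: the possible values of $\alpha$ form a space over $U$ with convex fibers and local sections, which has the same cohomology as $U$. The product of the insertions lies in $H^*_{U^-}(U)$, and we define
\[[\cQ]^{\vir}(\gamma_1,\dots,\gamma_n):=e(\mathsf s,\sigma)\cup\prod_i\ev_i^*\gamma_i\;\in H^*_{\cQ^c}(U)=H_*(\cQ^c).\]
For narrow insertions $f=0$, and this is the topological description \cite[Section 5]{CLL} of the cosection-localized class used in \cite{FJR,CR}.

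The Thom class is multiplicative for direct sums, and for extensions in which $\alpha$ factors through the quotient. Any two resolutions are quotients of a third by acyclic complexes, and the evaluation maps that this third one inherits are homotopic. Hence the class is independent of the resolution. It has the following properties.

\begin{enumerate}
\item[(V1)] \emph{Gluing.} The restriction to a boundary divisor of the stack of coarse curves is the class of the normalized curves with $\Delta$ inserted. Indeed, the chart $U$ for the nodal curves is the preimage of the graph of $\iota$ in the chart for their normalizations, with the same $B,\mathsf s,\sigma$. The factor $\mathbf r$ is the ramification of twisted curves over coarse curves \cite{AGV}.

\item[(V2)] \emph{Localization.} The usual formula holds for a torus that preserves the data. This is the Atiyah--Bott formula on $U$: over the fixed locus $\mathsf s$ and $\sigma$ have no moving part, so the Euler class of the moving part of $B$ factors out.

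\item[(V3)] \emph{Fibrations.} Suppose we add fields that do not occur in $W$, and the moduli space becomes $\cQ\times_\fB\cY$ with $p:\cY\to\fB$ proper. For a class $b$ on $\cY$, the pushforward of $b\cap[\cQ\times_\fB\cY]^{\vir}(\gamma)$ is the product of $[\cQ]^{\vir}(\gamma)$ with $p_*(b\cap[\cY]^{\vir})\in H^*(\fB)$. This follows from multiplicativity and the projection formula.
\end{enumerate}

For $n\ge1$ and $2g-2+n>0$, we define $\Omega_{g,n}$ by pushing the virtual classes forward to $\Mbar_{g,n}$ and summing them with weights $q^\beta$. By Riemann--Roch, the coefficient of $q^\beta$ has degree
\begin{equation}\label{degree}
\delta_{g,n}+\sum_i\deg\gamma_i-|\beta|,\qquad \delta_{g,n}:=(g-1)\dim X-\varrho\,(2g-2+n),
\end{equation}
where $\det V=\varrho\,\zeta$ on $\C^*_R$. Note that $\delta_{g,n}$ does not depend on the phase.

\subsection{Genus zero}\label{g0}

Write $\langle-,-\rangle$ for the two-point genus-zero correlators, summed over $\beta\ne0$ with weights $q^\beta$. Define
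\begin{align*}
S(z)\gamma&=\gamma+\sum_\mu\Big\langle\gamma,\frac{\phi_\mu}{z-\psi}\Big\rangle\phi^\mu,\\
\mathsf V(z,z')&=\sum_{\mu,\mu'}\Big\langle\frac{\phi_\mu}{z-\psi},\frac{\phi_{\mu'}}{z'-\psi}\Big\rangle\phi^\mu\otimes\phi^{\mu'}.
\end{align*}
For a power series $\mathbf t(z)$, let $P\mathbf t$ be the part of $S^{-1}\mathbf t$ with nonnegative powers of $z$.

\begin{lemma}\label{S}
\begin{enumerate}[(i)]
\item $(S(z)\otimes S(z'))\Delta=\Delta+(z+z')\mathsf V(z,z')$. In particular, $S(z)^{-1}$ is the adjoint of $S(-z)$.
\item $\mathbf t(z)+\sum_\mu\big\langle\mathbf t(-\psi),\frac{\phi_\mu}{z-\psi}\big\rangle\phi^\mu=SP\mathbf t$.
\item In the stable range, inserting $\mathbf t(-\psi)$ has the same effect as inserting $(P\mathbf t)(-\bar\psi)$, where $\bar\psi$ is pulled back from $\Mbar_{g,n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On chains of rational curves, $\psi_1+\psi_2$ is the boundary divisor. Part (i) follows from (V1) on writing $z+z'=(z-\psi_1)+(z'-\psi_2)+(\psi_1+\psi_2)$. It gives
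\[P\mathbf t=\mathbf t(z)+\sum_\mu\langle\mathbf u,\phi_\mu\rangle\phi^\mu,\qquad\mathbf u=\frac{\mathbf t(-\psi_1)-\mathbf t(z)}{\psi_1+z}.\]
By (V1), the integrand in $SP\mathbf t-\mathbf t$ is
\[\mathbf u+\frac{\mathbf t(z)+(\psi_1+\psi_2)\mathbf u}{z-\psi_2}=\frac{\mathbf t(-\psi_1)}{z-\psi_2},\]
which proves (ii). Part (iii) follows from the same formula for $P\mathbf t$, because $\psi-\bar\psi$ is the divisor on which the marking lies at the end of a chain.
\end{proof}

Let $\C^*$ rotate the parametrized component of a cap, with tangent weight $z$ at $0$. We define $\kappa(\gamma)$ by letting $\eta(\kappa(\gamma),\phi)$ be the sum, with weights $q^\beta$, of the equivariant integrals over caps with $\gamma$ at $0$ and $\phi$ at $\infty$. Each coefficient is polynomial in $z$, and both $S$ and $\kappa$ preserve degree when $\deg z=1$. On constant maps the integral is the pairing, as one sees by scaling $\alpha$ to zero. Hence $\kappa(\gamma)=\gamma|_X+O(q)$, and by Lemma \ref{kirwan} the values of $\kappa$ span $\cH^\theta[[z]]$.

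Now localize with respect to the rotation. Let $I_\gamma$ be the contribution of the fixed loci with no chain at $\infty$. Smoothing the node to a chain contributes $(-z-\psi)^{-1}$, so Lemma \ref{S}(i) gives
\begin{equation}\label{IS}
I_\gamma=S\kappa(\gamma).
\end{equation}

\begin{lemma}\label{module}
The kernel of $\kappa|_{z=0}$ is a submodule for $\sA\otimes K_\theta$, and $a\in\sA$ acts on the quotient by $(a\,\cup)+O(q)$. If $a_1,\dots,a_{2j}\in\sA\otimes K_\theta$ act by zero, then $\kappa(a_1\cdots a_{2j}\gamma)$ is divisible by $z^j$.
\end{lemma}

\begin{proof}
Multiply the virtual classes of chains and caps by $\exp(\pi_*t)$, where $t$ is a formal variable in a sufficiently large finite-dimensional subspace of $\sA$. This factor respects gluing, so \eqref{IS} persists. On the loci that define $I_\gamma$ we have $a|_0-a|_\infty=z\pi_*a$, and therefore
\begin{equation}\label{ode}
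(z\partial_a+a)I_\gamma=I_{a\gamma}.
\end{equation}
The operator $\nabla_a=S^{-1}(z\partial_a+a)S=z\partial_a+\Theta_a(t,z)$ thus satisfies $\nabla_a\kappa(\gamma)=\kappa(a\gamma)$. Since the values of $\kappa$ span, $\Theta_a$ has no pole at $z=0$. So $a$ acts by $\Theta_a(0,0)=(a\,\cup)+O(q)$. If $\Theta_a(0,0)=0$, then $\nabla_a$ raises the order of vanishing in $(t,z)$, when $t$ has weight one and $z$ has weight two. This proves the last claim.
\end{proof}

In particular, the vacua of $\cT^\theta$ are $\theta$-small. Everything in this section extends equivariantly to a torus that commutes with $\Gamma$ and preserves $W$, once its parameters are inverted. We use parts (ii) and (iii) of Lemma \ref{S} only when $\psi$ is nilpotent.

\section{Givental's Formalism and Direct Summands}\label{framed}

\subsection{Framed theories}

Fix a finitely generated commutative $\C$-algebra $\sA$ and an $\sA$-module $\bH$.

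\begin{definition}
A \emph{framed theory} over a field $K\supset\C$ consists of a finite-dimensional super vector space $H$ with a perfect pairing $\eta$, symmetric maps $\Omega_{g,n}:H^{\otimes n}\to H^*(\Mbar_{g,n};K)$ for $n\ge1$, and a linear map $\kappa:\bH_K\to H[[z]]$, all even, such that:
\begin{enumerate}
\item $\kappa|_{z=0}$ is surjective, and its kernel is an $\sA_K$-submodule;
\item if $\mathfrak a\subset\sA_K$ is the annihilator of $H$, then $\kappa(\mathfrak a^j\bH_K)$ tends to zero $z$-adically as $j\to\infty$.
\end{enumerate}
Its \emph{vacua} are the homomorphisms $\sA_K/\mathfrak a\to\overline K$. The multiplicity of a vacuum is the dimension of its generalized eigenspace.
\end{definition}

By Lemma \ref{module}, each phase defines a framed theory $\cT^\theta$ over $K_\theta$. Two framed theories with no common vacuum have a direct sum, in which the classes with inputs from both summands vanish.

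An isomorphism $R:H[[z]]\to H'[[z]]$ is \emph{symplectic} if $(R(z)\otimes R(-z))\Delta=\Delta'$. In this case $R^*\Omega'$ denotes Givental's sum over stable graphs, with $\Omega'$ at the vertices, $R(-\psi)$ at the legs, and
\[\frac{\Delta'-(R(-\psi)\otimes R(-\psi'))\Delta}{\psi+\psi'}\]
at the edges. This operation is compatible with composition and preserves the gluing axioms \cite[Section 2]{PPZ}. An \emph{equivalence} is a symplectic $R$ with $\kappa'=R\kappa$ and $\Omega=R^*\Omega'$. The first condition determines $R$, so an equivalence is defined over any field over which both theories are.

Equivalence classes have normal forms. Choose $\gamma_i\in\bH$ such that the $\kappa(\gamma_i)$ are the columns of an invertible matrix $\mathsf K(z)$, and write
\[\eta(\mathsf K(-z)\,\cdot\,,\mathsf K(z)\,\cdot\,)=\eta_0(\,\cdot\,,\mathsf G(z)\,\cdot\,),\qquad\mathsf G(0)=1.\]
Then $\mathsf K\mathsf G^{-1/2}$ is symplectic. The theory pulled back along it depends only on the $\gamma_i$ and the equivalence class.

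\subsection{Summands}

A set $\Sigma$ of vacua of $\cT$ is \emph{split} if $\cT\simeq\cT_\Sigma\oplus\cT'$, where $\cT_\Sigma$ has vacua $\Sigma$ and $\cT'$ has the remaining ones.

\begin{lemma}\label{split}
The summand $\cT_\Sigma$ is determined by $\Sigma$ up to equivalence. The split sets form a Boolean algebra, and $\cT$ is equivalent to the direct sum over any partition into split sets. If $\cT$ and $\Sigma$ are defined over $K$ and $\Sigma$ is split over an extension of $K$, then it is split over $K$.
\end{lemma}

\begin{proof}
The map $\kappa$ extends to the $\mathfrak a$-adic completion of $\bH_K$, and $\Sigma$ defines an idempotent $e_\Sigma$ in the completion of $\sA_K$. If $\Sigma$ is split, then the projector $\Pi_\Sigma$ of $H[[z]]$ onto the summand satisfies
\begin{equation}\label{proj}
\Pi_\Sigma\,\kappa(\gamma)=\kappa(e_\Sigma\gamma).
\end{equation}
So these self-adjoint projectors are unique, commute with one another, and are defined over $K$. By the square root construction above, each piece of the resulting orthogonal decomposition is symplectically isomorphic to $H_i[[z]]$ for some $H_i$ with a constant pairing. Two such trivializations differ by a block-diagonal transformation, which preserves the vanishing of mixed classes. Hence splitting can be tested in any one of them. Testing it in a trivialization over $K$, or in one adapted to several projectors at once, proves the claims.
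\end{proof}

Consequently, a theory whose vacua are covered by split sets is determined up to equivalence by the corresponding summands.

\subsection{Reduction}\label{red}

Let $F$ be algebraically closed. We write $F[[\epsilon]]$ and $F((\epsilon))$ for series in a fixed, sufficiently divisible root of $\epsilon$. A theory over $F((\epsilon))$ is \emph{integral} if it is equivalent to one defined over $F[[\epsilon]]$, with $\eta$ perfect and $\kappa|_{z=0}$ surjective over that ring. Setting $\epsilon=0$ then gives a theory over $F$, well defined up to equivalence, whose vacua are the reductions of the original ones.

\begin{lemma}\label{integral}
Suppose that the vacua of $\cT$ are covered by split sets $\Sigma_i$ with integral summands, and that two vacua with the same reduction always lie in the same sets $\Sigma_i$. Then $\cT$ is integral, and the reduction of each $\cT_{\Sigma_i}$ is a summand of the reduction of $\cT$.
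\end{lemma}

\begin{proof}
The atoms of the Boolean algebra generated by the $\Sigma_i$ have disjoint reductions. A general $a\in\sA$ separates these reductions, so the idempotent of each atom is a limit of elements of $F[[\epsilon]][a]$. By \eqref{proj}, its projector preserves the integral structure of any $\cT_{\Sigma_i}$ that contains the atom. So the summand of each atom is integral. Their direct sum is integral by the Chinese remainder theorem.
\end{proof}

Given a grading on $\bH$ and $\sA$, we define the \emph{rescaling} of a theory by replacing $\eta$, $\Omega_{g,n}$, and $\kappa(\gamma)(z)$ with
\[\epsilon^{\dim X}\eta,\qquad\epsilon^{\deg-\delta_{g,n}}\Omega_{g,n},\qquad\epsilon^{-\deg\gamma}\kappa(\gamma)(\epsilon z),\]
where $\deg$ in the middle term is the degree on $\Mbar_{g,n}$. For a stable graph with $e$ edges, $\delta_{g,n}=e\dim X+\sum_v\delta_{g(v),n(v)}$. Hence rescaling preserves equivalences, replacing $R(z)$ with $R(\epsilon z)$.

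\section{Hecke Relations}\label{hecke}

The following relations hold in every phase. A rational cocharacter $\xi$ of $G$ defines a degree, which we also denote by $\xi$.

\begin{lemma}\label{step}
Let $\xi$ be a rational cocharacter of $T_h$ such that the points $he^{-2\pi it\xi}$ with $0<t\le1$ lie in one cell, and put $h_0=he^{-2\pi i\xi}$. Then $V^{h_0}=(V^h)^\xi$ and $Z_{h_0}=Z_h^\xi$. For $\delta\in\bH_{h_0}$, we have
\[\kappa(\Ind_\xi\delta)\equiv q^\xi\kappa(\delta)\pmod z,\qquad\deg\Ind_\xi\delta=\deg\delta+|\xi|.\]
\end{lemma}

\begin{proof}
The first assertion follows from the definition of cells. Let $\varpi$ be the coarse coordinate at $0$. In a local trivialization of a cap with monodromy $h$, the section is a Puiseux series $u=\sum_{j\ge0}u_j\varpi^j$ with $hu_j=e^{2\pi ij}u_j$. Changes of trivialization are $G$-valued series of the same kind in $\mathrm{End}(V)$.

Multiplication by $\varpi^{-\xi}$ changes the monodromy to $h_0$ and lowers the degree by $\xi$. On a $\xi$-weight space of weight $w$, it replaces the exponent $j$ with $j-w$. By the hypothesis on $\xi$, we have $j-w\ge0$ exactly when $j>0$, or when $j=0$ and $w\le0$. Apply this to both $V$ and $\mathrm{End}(V)$. It shows that a cap with monodromy $h_0$ and degree $\beta-\xi$ is the same as a cap with monodromy $h$ and degree $\beta$, together with a lift of its value at $0$ along
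\[[(V^h)^{\le0}/P_\xi]\to[V^h/Z_h].\]
Since evaluation is smooth on a chart $U$, the same base change turns a chart for the second moduli space into a chart for the first, with the same $B$, $\mathsf s$, $f$, and $\sigma$. The congruence now follows from the projection formula. The comparison of exponents also gives
\[\age_{h_0}(V)=\age_h(V)-|\xi|+\dim(V^h)^{>0},\]
and likewise for $\mathfrak g$, whose determinant has weight zero. This proves the formula for the degree.
\end{proof}

\begin{corollary}\label{move}
Let $\ell$ be a linear map from the space of degrees to a totally ordered $\Q$-vector space, and let $\xi$ be as in Lemma \ref{step}, with $\ell(\xi)>0$. Then there is a cocharacter $\beta$ with $\ell(\beta)>0$ such that $h_1=he^{-2\pi i\beta}$ is special and
\[\kappa(\Ind_\xi\delta)\equiv q^\beta\kappa(\Ind_{\xi-\beta}\delta)\pmod z,\]
where the induction on the right takes values in $\bH_{h_1}$.
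\end{corollary}

\begin{proof}
The point $\xi$ is a convex combination of the vertices of its cell, so $\ell$ is positive at some vertex $\beta$. Apply Lemma \ref{step} to $(h,\xi)$ and to $(h_1,\xi-\beta)$.
\end{proof}

For $\P^{n-1}$, this is the relation $H^n=q$ of quantum cohomology.

\section{Localization in the Master Model}\label{loc}

\subsection{Construction}

Let $\theta_1,\dots,\theta_m$ represent the chambers, and put $N=m+\dim\hG+1$. The $\Gamma$-representation $E=V\oplus(\det V)^{-1}$ is faithful and has trivial determinant. Let $r=\dim E$ and
\[V_\fl=\bigoplus_{i=1}^{r-1}\Hom(\C^i,\C^{i+1}),\qquad G_\fl=\prod_{i=1}^{r-1}GL_i,\]
where $\C^r=E$. For characters $\mu$ of $G_\fl$ near $\det V_\fl$, the GIT quotient of $V_\fl$ is the variety $\Fl$ of complete flags in $E$.

Choose $\chi_1,\dots,\chi_N\in\hG$ with $\sum\chi_b=0$. We take them divisible enough to be characters of $\Gamma$ that are trivial on all special elements. Let $s$ be the standard character of a further group $\C^*$, and let the coordinate $p_b$ of $\C^N$ have weight $\chi_b+s$. The \emph{master model} is
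\[\tilde V=V\oplus V',\quad\tilde G=G\times G',\qquad V'=V_\fl\oplus\C^N,\quad G'=G_\fl\times\C^*,\]
with the same $W$ and $\C^*_R$. It is compact because $\C[V']^{G'}=\C$. Note that $\det\tilde V=\det V+\det V_\fl+Ns$.

\begin{lemma}\label{git}
The $\chi_b$ and a character $\mu$ near $\det V_\fl$ can be chosen so that $\vartheta=\det V+\mu+Ns$ has the following properties.
\begin{enumerate}[(i)]
\item It is a phase.
\item $\tilde V^{ss}(\vartheta)\subset\tilde V^{ss}(\det\tilde V+\chi)$ for all small $\chi\in\hG\oplus\Q s$.
\item For $a\le m$, the locus in $\tilde V^{ss}(\vartheta)$ where $p_b=0$ for all $b\ne a$ is $V^{ss}(\theta_a)\times V_\fl^{ss}\times\C^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the locus in (iii), the effective stability parameter is $\det V+\mu-N\chi_a$. So (iii) holds whenever $-\chi_a$ is large and lies in a narrow cone around $\theta_a$. The tuples $(\chi_b)$ with this property are Zariski dense among those with sum zero, so we may also take them to be general.

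A semistable point $(v,\phi,p)$ has $\phi\in V_\fl^{ss}$ and $p\ne0$. Fix a maximal torus of $G\times G_\fl$, and let $\fs$ be the space of its rational cocharacters that fix $(v,\phi)$. Only finitely many $\fs$ occur. Let $J=\{b\,|\,p_b\ne0\}$, and let $\fs_J\subset\fs$ be the subspace on which the $\chi_b$ with $b\in J$ agree. The cocharacters that fix $(v,\phi,p)$ are the elements of $\fs_J$, extended by $s=-\chi_b$. Semistability therefore forces
\begin{equation}\label{wall}
\det V+\mu-N\chi_b=0\quad\text{on }\fs_J,\qquad b\in J.
\end{equation}

Take first $\mu=\det V_\fl$. We claim that, for general $\chi_b$, equation \eqref{wall} implies that $\hG$ vanishes on $\fs_J$. If $J$ contains every index, this holds because the differences of the $\chi_b$ span $\hG$. Otherwise we can add a common character to the $\chi_b$ with $b\in J$, compensating at an index outside $J$. This leaves $\fs_J$ unchanged, and for a general character it violates \eqref{wall} unless $\hG$ vanishes on $\fs_J$. The claim follows.

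Now let a cocharacter have a limit at a $\det\tilde V$-semistable point. If $\det\tilde V$ vanishes on it, then the limit is a semistable fixed point, so $\hG\oplus\Q s$ vanishes on it too. The Hilbert--Mumford criterion involves only finitely many polyhedral cones, so $\tilde V^{ss}(\det\tilde V)\subset\tilde V^{ss}(\det\tilde V+\chi)$ for small $\chi\in\hG\oplus\Q s$. This gives (ii), since $\tilde V^{ss}(\vartheta)\subset\tilde V^{ss}(\det\tilde V)$ for $\mu$ near $\det V_\fl$.

Finally, the characters of $G_\fl$ separate the points of $\fs$, because they determine the weights on the faithful representation $E$. For general $\mu$, equation \eqref{wall} therefore implies $\fs_J=0$. No semistable point is then fixed by a nonzero cocharacter, which gives (i).
\end{proof}

Let $M$ be the quotient in the phase $\vartheta$. The torus $T=(\C^*)^N$ scales the $p_b$, with equivariant parameters $\lambda_b$. Write the Novikov variables of $G$, $G_\fl$, and $\C^*$ as $q$, $x$, and $y$. Let $\bK$ be the field of Hahn series in these variables over $\overline{\C(\lambda)}$, with rational exponents and a total order refining $\vartheta$. Let $k_0\subset k\subset\bK$ be the subfields of series in $x$ and in $(x,y)$. All three fields are algebraically closed.

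We denote the $T$-equivariant theory of $M$ by $\cT^M$. Its frame $\tilde\bH$ is a sum of spaces
\begin{equation}\label{frame}
\tilde\bH_{(h,h')}=\bH_h\otimes H^*(BZ_{h'}),\qquad(h,h')\in G\times G'.
\end{equation}
Besides the special classes of $\tilde G$, we include the finitely many classes for which $h$ is special, $h'\in G_\fl$, and the order of $h'$ divides that of $h$. The sum of these last spaces is a submodule $\bH'\subset\tilde\bH$ over $H^*(B\tilde G)$.

\begin{proposition}\label{rational}
After refining $\bL$, the theory $\cT^M$ is defined over $k_0(y^{1/e})(q)$ for some integer $e$.
\end{proposition}

\begin{proof}
Fix homogeneous insertions that are polynomial in $\lambda$. By properness, each coefficient of $\Omega_{g,n}$, and each integral over caps, is polynomial in $\lambda$ and $z$. By the degree formula, it vanishes once $\tilde\beta(\det\tilde V)$ is large. On the other hand, Lemmas \ref{bound} and \ref{git}(ii) bound $\tilde\beta(\det\tilde V\pm\chi)$ from below for small $\chi\in\hG\oplus\Q s$. Hence the exponents of $q$ and $y$ are bounded. Their denominators are bounded uniformly, since there are finitely many sectors.
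\end{proof}

\subsection{Graph contributions}

Call a component of a $T$-fixed quasimap \emph{moving} if $T$ acts nontrivially on its coarse curve. Since there are no rational tails, every moving component is a rational bridge. Let $\Omega^0,S^0,\mathsf V^0,\kappa^0$ be the contributions of the fixed loci that have no moving component. On such a locus, a finite cover of $T$ acts on the bundle through a homomorphism $\rho$ to $\tilde G$, whose conjugacy class is constant along the curve. So these series are direct sums over $\rho$, in accordance with the decomposition of the localized state space over $M^T$.

Each summand satisfies (V1), so Section \ref{g0} applies to it and yields a framed theory $\cT_\rho$. Modulo terms of positive order, its only vacuum is the homomorphism $H^*(B\tilde G)\to\C[\lambda]$ given by $\rho$. Different summands thus have disjoint vacua.

\begin{proposition}\label{localization}
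Over $\bK$, we have $\cT^M\simeq\bigoplus_\rho\cT_\rho$.
\end{proposition}

\begin{proof}
We expand all rational functions at $z=0$ and $z'=0$. Let $\mathsf A(z)-1$ be the contribution to $S^M(z)-1$ of the fixed chains whose second marking lies on a moving component. Let $\mathsf B(z,z')$ be the contribution to $\mathsf V^M$ of the chains with both markings on moving components. These are power series, because the relevant cotangent lines have nonzero weights.

Smoothing a node between a moving and a nonmoving component contributes $(-\psi-\psi')^{-1}$. Cut each chain where its nonmoving ends begin, and apply Lemma \ref{S}(ii), with $P$ formed from $S^0$. This gives
\[S^M=S^0R,\qquad\mathsf V^M=\mathsf V^0+(S^0P\otimes S^0P)\mathsf B,\qquad\text{where }R:=P\mathsf A.\]
Comparing Lemma \ref{S}(i) for $S^M$ and for $S^0$, we find
\begin{equation}\label{edge}
(z+z')(P\otimes P)\mathsf B=(R(z)\otimes R(z'))\Delta-\Delta.
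\end{equation}
In particular, $R$ is symplectic.

For stable $(g,n)$, take as vertices the maximal connected nonmoving subcurves that lie in the stable range. The rest of the curve consists of chains, which meet the vertices along moving components. So (V2) expresses $\Omega^M$ as a sum over stable graphs, with descendant insertions $\mathsf A(-\psi)$ on the legs and $\mathsf B(-\psi,-\psi')$ on the edges. Lemma \ref{S}(iii) and \eqref{edge} turn this sum into $R^*\Omega^0$.

Finally, the caps that define $I_\gamma$ have no moving component. So \eqref{IS} gives $S^M\kappa^M=S^0\kappa^0$, that is, $\kappa^0=R\kappa^M$.
\end{proof}

For $a\le m$, let $\cT_a$ be the summand of the fixed component in Lemma \ref{git}(iii). This component is the bundle of flags in $E$ over $X_{\theta_a}$.

\section{Vertex Correspondence}\label{vertex}

We now extract $\cT^{\theta_a}$ from $\cT_a$. Put $\Phi(s)=\prod_b(s+\lambda_b)$. For $1\le a\le N$, let $s_a\in k$ be the root of $\Phi(s)=y$ with constant term $-\lambda_a$, and set
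\[c_a^\beta=\prod_b(s_a+\lambda_b)^{-\beta(\chi_b)}.\]
The exponents are integers for all degrees that occur in the original model.

Let $\cA$ be the small quantum cohomology ring of $\Fl$ over $k_0$, with trace $\tr$. We use two facts about it. It is semisimple \cite{Ko}. It is also a quotient of $H^*(BG_\fl)\otimes k_0$, and the trace of a class is the generating series of its integrals over the hyperquot schemes of $\P^1$ \cite{CF}.

Grade \eqref{frame} by the degree of the first factor. All rescalings use this grading and the numbers $\delta_{g,n}$ and $\dim X$ of the original model.

\begin{proposition}\label{leading}
Substitute $\epsilon^{|\beta|}q^\beta$ for $q^\beta$ in $\cT_a$, restrict the frame to $\bH'$, and rescale. The result is integral. Its reduction is the tensor product of $\cT^{\theta_a}|_{q^\beta\mapsto c_a^\beta q^\beta}$ with the topological field theory of the Frobenius algebra $(\cA,\tr/\Phi'(s_a))$. It is framed by
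\[\gamma\otimes\alpha s^l\mapsto\kappa^{\theta_a}(\gamma)\otimes\pi_h(\alpha)s_a^l\qquad(\gamma\in\bH_h),\]
where $\alpha$ ranges over the flag factors of $\bH'$. The maps $\pi_h$ to $\cA$ are surjective, $H^*(BG_\fl)$-linear, defined over $k_0$, and independent of $a$.
\end{proposition}

\begin{proof}
Consider a family of twisted curves with ordinary and open markings. Suppose that it carries a bundle $\cE$ of rank $r$ and degree zero, whose monodromies have determinant one, and line bundles $\cL_1,\dots,\cL_N$ pulled back from the coarse curves. Let $\cY$ be the relative moduli space of quasimaps with gauge group $G'$ and fields $(\phi,p_a)$, twisted by these bundles. It is proper over the base in each degree. We give it the class
\[\frac{[\cY]^{\vir}}{\prod_{b\ne a}e_T\big(R\pi_*(\cL_b\otimes\cL_s)\big)}.\]

The moduli spaces of $\cT_a$ map to those of $X=X_{\theta_a}$ by forgetting the auxiliary fields and contracting the bridges that become constant. This presents them as $\cQ\times_\fB\cY$, where $\cE$ and $\cL_b$ are associated to $E$ and $\chi_b$. By Leray--Hirsch, the state space of $\cT_a$ has a basis of products $\gamma\alpha$, where $\gamma$ lies in the $h$-sector of $\cH^{\theta_a}$ and $\alpha$ is an equivariant lift of a class on $\Fl^h$.

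By (V3), a class of $\cT_a$ with such insertions is the corresponding class of $X$ multiplied by a cohomology class on $\fB$. The same holds for caps, equivariantly. In the basis $\epsilon^{-\deg\gamma}\gamma\alpha$, formula \eqref{degree} shows that the degree-$j$ part of the multiplier acquires exactly the factor $\epsilon^j$. Similarly, the inverse pairing is that of $X$ times the twisted equivariant diagonal of $\Fl^h$. So the rescaled theory is defined over power series in $\epsilon$. Its reduction is obtained by keeping the degree-zero part $\mathsf Z$ of the multiplier, which is the sum of the integrals over a single fiber of $\cY$. It remains to compute $\mathsf Z$.

The stack of smooth orbifold curves with vector bundles of given degree and monodromies is connected. So $\mathsf Z$ depends only on the genus, the monodromies, the insertions, and the degrees $d_b$ of the $\cL_b$. When the curve degenerates, $\mathsf Z$ satisfies the gluing formula, with no sum over the monodromy of $\cE$ at the node.

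Parametrized cylinders with all $d_b=0$ give maps between the spaces $H^*(\Fl^h)\otimes k$, compatible with composition. The map from such a space to itself is idempotent. Computed with a constant bundle, it is the identity plus terms of positive order. It is therefore the identity, and all of these maps are isomorphisms. We use them to identify each $H^*(\Fl^h)\otimes k$ with $H^*(\Fl)\otimes k$.

Now degenerate the curve so that each marking lies on its own rational component, and so that the degrees $d_b$ are carried by one further component. This exhibits $\mathsf Z$ as the topological field theory of a commutative Frobenius algebra. In it, an open insertion $\alpha$ becomes an element $\pi_h(\alpha)$, and the degrees $d_b$ contribute one further element. The leading term of $\pi_h$ is restriction to $\Fl^h$, so $\pi_h$ is surjective. It is linear over $H^*(BG')$, since a characteristic class can be moved to a new open marking.

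To identify the algebra, take $\P^1$ with open markings only. Then $\cY$ is the product of a space of quasimaps to $\Fl$ with a projective space of sections $p_a$. With $s^l$ inserted, the second factor contributes
\[\sum_{j\ge-d_a}y^j\operatorname*{Res}_{s=-\lambda_a}\frac{s^l\,ds}{\prod_b(s+\lambda_b)^{j+d_b+1}}=\frac{s_a^l}{\Phi'(s_a)}\prod_b(s_a+\lambda_b)^{-d_b},\]
as one sees by summing the geometric series on a small circle around $-\lambda_a$. If $\cE$ is trivial, then the first factor is a hyperquot scheme and contributes $\tr$. Since $\pi_1$ is surjective, it follows that the algebra is $(\cA\otimes k,\tr/\Phi'(s_a))$, that $s$ acts by $s_a$, and that the degrees $d_b=\beta(\chi_b)$ contribute the scalar $c_a^\beta$. Adding one twisted open marking expresses $\tr(\pi_h(\alpha)\,\cdot\,)$ by flag integrals alone. So $\pi_h$ is defined over $k_0$ and is independent of $a$. The reduced pairing is perfect and the reduced frame is surjective, which completes the proof.
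\end{proof}

\section{Phase Transitions}\label{transitions}

\subsection{Conjugating the fixed loci}

Enlarge $\bL$ and $e$ so that the finitely many monomials given by Corollary \ref{move} for the master model lie in $k_0(y^{1/e})(q)$. Extend $c_1$ to a homomorphism $\bL\to k^*$. Let $\cM$ be the theory over $k(q)((\epsilon))$ obtained from $\cT^M$ by the substitution
\[q^\beta\mapsto c_1^{-\beta}\epsilon^{|\beta|}q^\beta,\]
followed by rescaling. This makes sense by Proposition \ref{rational}.

Let $F_a$ be defined like $K_{\theta_a}$, but with coefficients in $k$. Fix an algebraically closed field $F\supset k(q)$ into which every $F_a$ embeds over $k(q)$, and let $j:F_a\to F$ be such an embedding.

The polynomial $\Phi(s)-y$ is irreducible over $k_0(y^{1/e})$, by Eisenstein's criterion in the variable $y^{1/e}$ at the prime $s+\lambda_1$. So for each $b\le N$ there is an automorphism $\tau$ of $k$ over $k_0(y^{1/e})$ with $\tau(s_a)=s_b$. Consider the ring of series $\sum f_\beta q^\beta\in\bK$, with $f_\beta\in k$, that are supported in a translate of the dual of $C_{\theta_a}$ and have $|\beta|$ bounded below. It embeds in $F_a((\epsilon))$ by
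\begin{equation}\label{conj}
\sum f_\beta q^\beta\mapsto\sum\tau(f_\beta)\,c_1^{-\beta}\epsilon^{|\beta|}q^\beta.
\end{equation}
Both $\cT^M$ and $\cT_a$, the latter framed by $\bH'$, are defined over its fraction field. By Proposition \ref{localization} and Lemma \ref{split}, the second is a summand of the first over that field. Whatever the choice of $a$ and $\tau$, the map \eqref{conj} followed by rescaling takes $\cT^M$ to $\cM$.

Composing with $j$, we obtain a split set $\Sigma_{a,j}^b$ of vacua of $\cM$ over $F((\epsilon))$, of total multiplicity $r!\dim\cH^{\theta_a}$. Its summand is integral, with reduction as in Proposition \ref{leading}, except that $s_a$ is replaced by $s_b$ and $c_a$ by $c_b/c_1$. The reduced vacua are triples $(v,\omega,s_b)$. Here $v$ is a vacuum of $j\cT^{\theta_a}$ with $q$ rescaled by $c_b/c_1$, and $\omega$ is a character of $\cA$. In particular, the sets $\Sigma^1_{a,j},\dots,\Sigma^N_{a,j}$ are disjoint.

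\subsection{Counting vacua}

Fix $a$, $j$, and $\theta\in C_{\theta_a}$. Extend the valuation $\nu_\theta$ of $F_a$, which is trivial on $k$, to $F$. On the algebraic closure of $F((\epsilon))$, let $\nu$ be the lexicographic composite of three valuations: first the order in $\epsilon$, then $\nu_\theta$, and last an extension of the valuation of $k$ to the residue field of $\nu_\theta$. Let $\O_\nu$ be its valuation ring, with maximal ideal $\mathfrak m$.

\begin{lemma}\label{count}
The vacua of $\cM$ with values in $\O_\nu$ are exactly those of $\bigcup_b\Sigma^b_{a,j}$.
\end{lemma}

\begin{proof}
The vacua in this union have values in $\O_\nu$, because $v$ is $\theta$-small while $\omega$ and $s_b$ are integral in $k$. Let $\cN$ be the quotient of the state space of $\cM$ that corresponds to all vacua with values in $\O_\nu$. It suffices to prove that
\begin{equation}\label{ineq}
\dim\cN\le N\,r!\dim\cH^{\theta}.
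\end{equation}

Write $[\gamma\otimes\alpha]\in\cN$ for the image of a class in $\tilde\bH$ under the rescaled frame at $z=0$, and let $\cN^\circ$ be the $\O_\nu$-span of these images. The module $\tilde\bH$ is finitely generated over $H^*(B\tilde G)$, which acts on $\cN$ by operators integral over $\O_\nu$. So $\cN^\circ$ is finitely generated.

Let $Y=\Fl\times\P^{N-1}$. In the sector $(h,h')$, the factor $\alpha$ restricts to the $T$-equivariant cohomology of a component of $Y^h$, which may be empty. Allow $\alpha$ to have coefficients in $\C(\lambda)\subset\O_\nu$. We claim that $[\gamma\otimes\alpha]\in\mathfrak m\cN^\circ$ if $\gamma$ restricts to zero on $X_\theta$ or if $\alpha$ restricts to zero on $Y^h$. Since $\dim H^*(Y^h)=N\,r!$, the claim and Nakayama's lemma give \eqref{ineq}.

For a degree $\tilde\beta$ of the master model with $G$-component $\beta$, let $\ell(\tilde\beta)$ be the valuation $\nu$ of its substituted Novikov monomial divided by $\epsilon^{|\beta|}$. By Lemma \ref{kirwan}, we need only consider two cases.

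In the first, $\gamma=\Ind_\xi\delta$ with $\theta(\xi)>0$. Choose a central cocharacter $\xi'$ of $G'$ such that $\tilde\xi=(\xi,\xi')$ has only negative weights on $V'$. Then $\gamma\otimes\alpha=\Ind_{\tilde\xi}(\delta\otimes\alpha')$ with $\alpha'=\alpha$, and $\ell(\tilde\xi)>0$ because $\theta(\xi)>0$.

In the second, $\alpha=\Ind_{\xi'}\alpha'$ with $\vartheta(\xi')>0$. Put $\tilde\xi=(0,\xi')$ and $\delta=\gamma$, so that again $\ell(\tilde\xi)>0$. The class $\Ind_{\tilde\xi}(\delta\otimes\alpha')$ is the product of $\gamma$ with a $Z_h$-equivariant lift of $\alpha$. It differs from $\gamma\otimes\alpha$ by terms of higher degree in the first factor. After multiplication by $\epsilon^{-\deg\gamma}$, these terms map into $\mathfrak m\cN^\circ$.

In both cases, shrink $\tilde\xi$ and apply Corollary \ref{move} to the master model. It replaces $\Ind_{\tilde\xi}(\delta\otimes\alpha')$ with $\Ind_{\tilde\xi-\tilde\beta}(\delta\otimes\alpha')$ times the monomial of $\tilde\beta$, where $\ell(\tilde\beta)>0$. This last induction can be carried out in two stages. The stage for $(V',G')$ multiplies $\delta$ by characteristic classes. The stage for $(V,G)$ changes the degree as in Lemma \ref{step}. Every term of the result therefore has degree at least $\deg\gamma-|\beta|$ in the first factor. Multiplying by $\epsilon^{-\deg\gamma}$, we obtain an element of $\cN^\circ$ times a scalar of valuation $\ell(\tilde\beta)>0$. This proves the claim.
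\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\Sigma$ be the union of the sets $\Sigma^1_{a,j}$, over all $a\le m$ and all embeddings $j$. It is a union of subsets of a finite set, and it is split by Lemma \ref{split}. Every vacuum in $\Sigma$ has a reduction of the form $(v,\omega,s_1)$. Lemma \ref{count} shows that
\begin{equation}\label{criterion}
\text{it lies in }\Sigma^1_{a,j}\text{ if and only if }v\text{ is $\theta$-small},
\end{equation}
for any $\theta\in C_{\theta_a}$ and any extension of $\nu_\theta$ along $j$. Membership thus depends only on the reduction. By Lemma \ref{integral}, the summand $\cM_\Sigma$, framed by $\bH'$, is integral.

Its reduction is covered by summands $j\cT^{\theta_a}\otimes\cA$, where $\cA$ has the trace $\tr/\Phi'(s_1)$ for every $a$ and $j$. Choose a primitive idempotent $\mathbf e\in\cA$, with character $\omega$. The vacua with this value of $\omega$ form a split set, because they do so in each $j\cT^{\theta_a}\otimes\cA$. Take the corresponding summand. Frame it by $\bH$ through $\gamma\mapsto\gamma\otimes\alpha_h$, where $\pi_h(\alpha_h)=1$. Divide its pairing by $\mathsf d=\tr(\mathbf e)/\Phi'(s_1)$, and multiply its genus-$g$ classes by $\mathsf d^{\,g-1}$. The result is a framed theory $\cT$ over $F$ whose vacua are covered by split sets with summands $j\cT^{\theta_a}$.

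We now descend $\cT$. Let $\tau$ be an automorphism of $F$ that preserves $k$ and fixes $\C(q)$. It acts on $F_a$ through the coefficients, fixing $\cT^{\theta_a}$. So it takes $j\cT^{\theta_a}$ to $(\tau j\tau^{-1})\cT^{\theta_a}$, and it permutes our summands. By Lemma \ref{split}, $\tau\cT\simeq\cT$, and hence $\tau$ fixes the normal form of $\cT$. The fixed field of all such $\tau$ is $\C(q)$, so the normal form is defined over $\C(q)$.

Finally, let $\theta\in C_{\theta_a}$. By Lemma \ref{split}, $\cT^\theta$ is a summand of $\cT$ already over $K_\theta$. By \eqref{criterion}, its vacua are exactly the $\theta$-small ones. \qed

\subsection{Proof of Theorem \ref{main2}}

By construction, every vacuum $v$ of $\cT$ is conjugate over $\C(q)$ to a vacuum of some phase. Since each $\kappa^\theta$ is homogeneous, $v(a)$ is an algebraic function of $q$ that is homogeneous of degree $\deg a$. If $\det V=0$, it follows that $v$ is the zero vacuum, and all three claims hold.

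Otherwise, write $\C(q)=K_0(Q)$, where $K_0$ is generated by the monomials of degree zero and $Q$ is a monomial of positive degree. Then $v(a)$ is a power of $Q$ of degree $\deg a$ times an element of $\overline K_0$. The valuations $\nu_{\theta+t\det V}$ all agree on $K_0$. Extend them compatibly, using one embedding of $\overline K_0$ in the algebraic closure of the completion $\widehat K_0$. Then
\begin{equation}\label{flow}
\nu_{\theta+t\det V}(v(a))=\nu_\theta(v(a))+t\deg a.
\end{equation}

By homogeneity, the theories of all phases on this line are defined over $\widehat K_0(Q)$. By \eqref{flow}, their sets of small vacua increase with $t$, which proves (i). In case (ii), $\theta+t\det V$ stays in $C_\theta$ for all $t>0$, and for large $t$ every vacuum is small. In case (iii), the same holds for all $t<0$, and for very negative $t$ only the zero vacuum is small. The zero vacuum is defined over $\C(q)$ and is small in every phase, so Lemma \ref{split} gives the remaining assertions. \qed

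\subsection{Proof of Corollary \ref{cy}}

By Theorem \ref{main2}(ii), both $\cT^\pm$ are equivalent to $\cT$. Choose homogeneous $\gamma_i$ that give a basis for $\cT$. Let $\mathsf K_\pm$ have columns $\kappa^\pm(\gamma_i)$, and put $\mathsf I_\pm=L_\pm\mathsf K_\pm$. Since $q$ has degree zero, $\mathsf K_\pm$ and its inverse are polynomial in $z$. The expansion of any $\kappa(\gamma)$ in this basis is an invariant of equivalence, as is the Gram matrix of the basis. Both are therefore rational in $q$ and the same in the two phases. By \eqref{ode}, the matrices $\mathsf I_\pm$ solve one system
\[zq_i\partial_{q_i}\mathsf I=\mathsf I\,A_i(q,z)\]
with rational coefficients. By homogeneity we may set $z=1$.

Choose the $D_i$ to be a basis of the lattice dual to $\bL$ lying in the chamber, so that $S\mathsf K$ is a power series in the $q_i$. On a general line through the origin, the system has a formal fundamental solution that is the product of a unipotent matrix of logarithms and a power series. Its singularity is therefore regular, and the series converges on the line. By Hartogs' theorem on series that converge along an open set of lines, $S\mathsf K$ converges.

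The factorization $S\cdot\mathsf K$ is the block Gauss decomposition with respect to degree. So the entries of both factors are rational functions of the entries of the product. The same is then true of the classes $\Omega^\pm$, with coefficients in $\C(q)$, since they are obtained from the normal form of $\cT$ by finite graph sums. A formal series that is a quotient of convergent ones converges. Thus all these series converge, and they continue meromorphically along any path that avoids the poles of the $A_i$.

After continuation, $\bU=\mathsf I_-\mathsf I_+^{-1}$ is independent of $q$ and preserves degree. It is symplectic because the Gram matrices agree, and it matches all $I$-functions because their expansions in the basis agree. Lastly, $L_-^{-1}\bU L_+=\mathsf K_-\mathsf K_+^{-1}$ is the composite of the two equivalences with $\cT$. \qed

\subsection{Examples}

For a quasi-smooth complete intersection $Z=\{F_j=0\}$, let $G=\C^*$ act with weights $w_i$ on the $x_i$ and $-d_j$ on the $p_j$, and take $W=\sum p_jF_j(x)$. The critical locus lies in $\{x=0\}\cup\{p=0\}$, so the model is compact for all weights and degrees. It remains compact if $G$ is enlarged by a finite group of symmetries that commute with it and with $\C^*_R$. With ambient insertions, the positive phase is the quasimap theory of $Z$ up to signs \cite{CJW}, which is converted to Gromov--Witten theory by \cite{Zh}.

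If $\sum w_i=\sum d_j$, Corollary \ref{cy} applies without (A1) or (A2). The class $\gamma=[\{p=0\}]$ gives the usual $I$-functions, up to normalization. By \cite{Gi}, the genus-zero part of $\Omega^+=R^*\Omega^-$ says that $\bU$ identifies the Lagrangian subspaces centered at these $I$-functions, which is the form of the statement in \cite{CR}. If $\sum w_i>\sum d_j$, Theorem \ref{main2} shows that the negative phase is the summand of the positive phase at the zero vacuum. If $\sum w_i<\sum d_j$, the roles are reversed.

For a nonabelian example, let $A(x)$ be a general matrix of forms of degree $d$ in any number of variables. Take $G=\C^*\times GL_l$ and $W=\tr(PA(x)B)$, where $B$ has $l$ columns, $P$ has $l$ rows, and $\C^*$ acts on $(x,B,P)$ with weights $(1,0,-d)$. At a critical point with $x\ne0$, the product $BP$ is conormal to the rank stratum of $A(x)$ and annihilates the image of $dA$. So $BP=0$ by transversality. The invariants are generated by products of entries of $BP$ with forms of degree $d$, so the model is compact. Theorems \ref{main} and \ref{main2} thus compare, in all genera, the Springer resolutions of determinantal varieties with each other and with the remaining phases, for any size of the matrix and any sign of the canonical class.

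\end{document}
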